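\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem*{defn}{Definition}
\newtheorem{cor}{Corollary}

\newcommand{\N}{\mathbb{N}} \newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}} \newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Almost Reducibility of Non-Brjuno Pseudo-Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a converse to the Anosov--Katok construction. Every smooth
  area preserving pseudo-rotation of the disc, the sphere or the
  annulus with non-Brjuno rotation number is a $C^\infty$ limit of
  conjugates of the rotation, and has conjugates converging to the
  rotation. As a consequence, every transitive real-analytic
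  symplectic map of the disc or the sphere with zero topological
  entropy is such a limit, and none is isomorphic to a Diophantine
  rotation or to an odometer.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{pseudo-rotation} is an area preserving diffeomorphism of the
disc, the sphere or the annulus that has no more periodic points than
an irrational rotation. Anosov and Katok \cite{AK} obtained ergodic
examples as limits of conjugates of rotations. By estimating the
conjugacies, Fayad and Saprykina \cite{FS} and Fayad, Saprykina and
Windsor \cite{FSW} made the method work for every Liouville rotation
number $\alpha$. Their examples are, respectively, weakly mixing and
isomorphic to the circle rotation $R_\alpha$.

Does every smooth pseudo-rotation arise as a $C^\infty$ limit of
conjugates of rotations? This question goes back to Herman \cite{H}.
Its companion asks whether every smooth pseudo-rotation is almost
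reducible, that is, has conjugates converging to a rotation
\cite[Question 8]{FK18}. Bramham \cite{B} obtained approximation by
periodic maps on the disc in the $C^0$ topology. Bramham and Zhang
\cite{BZ} answered the first question on the annulus for a Baire
generic rotation number. Avila and Krikorian have announced almost
reducibility for maps close to a rotation (see \cite{FK18}).

We answer both questions, on all three surfaces and with no closeness
assumption, for every non-Brjuno rotation number. We start from the
work of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ}, who showed
that these maps have iterates close to the identity. Such an iterate
is nearly the time-one map of a Hamiltonian flow. Our main step is a
polynomial lower bound for the speed of that flow. It gives
action-angle coordinates whose derivatives are small compared with the
inverse of the error.

Let $M$ be the closed disc, the sphere or the closed annulus, with its
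standard area $\mu$ of total mass one and its standard action $S_t$ of
$\T=\R/\Z$. The fixed points of this action are the \emph{poles}. The
poles and the boundary circles are the two \emph{ends} of $M$, and
their complement is an open annulus $M^*$. Precisely, a
pseudo-rotation is a map $f\in\diff^\infty(M,\mu)$ that preserves the
orientation and each end, and has no periodic point in $M^*$. By work
of Franks \cite{F1,F2}, all orbits of $f$ have the same irrational
rotation number $\alpha$. This includes orbits on the boundary and on
the circles of directions at the poles. We write $\|\cdot\|_r$ for
$C^r$ norms, regarding $M$ as a subset of $\R^3$, and $\|x\|$ for the
distance from $x\in\R$ to $\Z$.

\begin{defn}
  An irrational number with continued fraction denominators $q_n$ is
  \emph{non-Brjuno} if $\sum_n q_n^{-1}\log q_{n+1}=\infty$. A
  pseudo-rotation $f$ with rotation number $\alpha$ is \emph{strongly
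  almost reducible} if there are $h_n\in\diff^\infty(M,\mu)$ such that
  \begin{equation}\label{eq:SAR}
    \|h_n\|_r^{\,p}\;\|f-h_nS_\alpha h_n^{-1}\|_r\longrightarrow0
    \qquad\text{for all } r,p\in\N .
  \end{equation}
\end{defn}

Condition \eqref{eq:SAR} implies both $h_nS_\alpha h_n^{-1}\to f$ and
$h_n^{-1}fh_n\to S_\alpha$ in $C^\infty$.

\begin{thm}\label{thm:main}
  Every pseudo-rotation of $M$ with non-Brjuno rotation number is
  strongly almost reducible.
\end{thm}

The examples of \cite{FS} and \cite{FSW} can be taken arbitrarily
close to $S_\alpha$. Their conjugates therefore accumulate on every
pseudo-rotation with non-Brjuno rotation number $\alpha$. We deduce
Theorem \ref{thm:main} from a criterion that holds for every rotation
number.

\begin{thm}\label{thm:criterion}
  A pseudo-rotation $f$ with rotation number $\alpha$ is strongly
  almost reducible if and only if there are integers $k_n\ge1$ with
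  $\|k_n\alpha\|\to0$ and
  \begin{equation}\label{eq:growth}
    \log\|f^{k_n}\|_r=o\bigl(\log\|k_n\alpha\|^{-1}\bigr)
    \qquad\text{for every } r\in\N .
  \end{equation}
\end{thm}

For instance, \eqref{eq:growth} holds whenever $\alpha$ is Liouville
and $\|Df^k\|_0$ grows at most polynomially, by \eqref{eq:chain}
below. However, ``non-Brjuno'' cannot be replaced by ``Liouville'' in
Theorem \ref{thm:main}. Condition \eqref{eq:growth} forces
$f^{k_n}\to\mathrm{id}$, whereas Wang, Yu and Zhou \cite{WYZ} have
constructed mixing pseudo-rotations with Liouville rotation number.

The same construction gives an obstruction to smooth realization.

\begin{thm}\label{thm:eigen}
  Let $f$ be a pseudo-rotation with non-Brjuno rotation number. If
  $e^{2\pi i\beta}\ne1$ is an eigenvalue of $f$ on $L^2(M,\mu)$, then
  $\beta$ is irrational and non-Brjuno.
\end{thm}

By \cite{FSW}, every non-Brjuno $\beta$ does occur. That paper asks
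whether Diophantine rotations have smooth models on manifolds other
than the circle, and \cite{FKa} asks for smooth models of odometers.
Transitive, and even ergodic, analytic pseudo-rotations of the disc
and the sphere exist by work of Berger \cite{Be} and Delaporte
\cite{D}, so both questions make sense in that class. There the answer
to both is negative.

\begin{cor}\label{cor:analytic}
  Let $f$ be a real-analytic, area and orientation preserving
  diffeomorphism of the disc or the sphere with zero topological
  entropy.
  \begin{enumerate}
  \item If $f$ is topologically transitive, then it is a $C^\infty$
    limit of area preserving conjugates of a single non-Brjuno
    rotation.
  \item The map $f$ is not measure-theoretically isomorphic to an
    odometer, nor to $R_\beta$ for any Brjuno (in particular, any
    Diophantine) $\beta$.
  \end{enumerate}
\end{cor}

We do not settle Herman's question for pseudo-rotations that violate
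\eqref{eq:growth}. By Theorem \ref{thm:main}, all of these have Brjuno
rotation number.

\section{Construction}

\subsection{Outline}

Assume \eqref{eq:growth} and put $g=f^{k_n}$ and $\eps=\|k_n\alpha\|$.
We show that $g$ is close to the identity. We then find a Hamiltonian
$H$ whose time-one map equals $g$, and which is invariant under $f$,
up to errors smaller than every power of $\eps$.

The difficulty is that $\nabla H$ could be as small as these errors at
points other than the poles. We rule this out in Proposition
\ref{prop:band}. A non-degenerate near-zero of $\nabla H$ would give a
periodic point of $f$. A degenerate one would delay nearby orbits for
longer than the rotation number allows. The action-angle coordinates
of $H$ therefore satisfy bounds polynomial in $1/\eps$. In these
coordinates $f$ is almost a twist map, and its rotation number forces
it to be almost $S_\alpha$.

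\subsection{Reduction}

We first reduce Theorems \ref{thm:main} and \ref{thm:criterion} to the
sufficiency of \eqref{eq:growth}. We use the following growth gap. It
applies to pseudo-rotations, whose only periodic points are the poles,
which are elliptic.

\begin{prop}[\cite{AFLXZ}]\label{prop:gap}
  Let $f$ be a $C^2$ area preserving diffeomorphism of a compact
  surface with no hyperbolic periodic point. There are
  $\lambda\in(0,1)$ and an integer $K\ge2$ such that, for every
  sequence of integers with $N_0\ge K$ and $N_i\ge K^{N_{i-1}}$, we
  have $\log\|Df^{N_i}\|_0\le\lambda^iN_i$ for all $i$.
\end{prop}

Put $t_0=K$ and $t_{i+1}=K^{t_i}$, and write $\ell(q)=i$ when
$t_i\le q<t_{i+1}$. Let $q_n$ be the denominators of $\alpha$. Call
$n$ \emph{good} if $\ell(q_n)\ge2$ and
$\log q_{n+1}\ge q_n/\ell(q_n)^2$. The next lemma is a variant of
\cite[Lemma 3.2]{AFLXZ} and of the estimates that follow it.

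\begin{lem}\label{lem:good}
  If $\alpha$ is non-Brjuno, then
  $\sum_{n\text{ good}}q_n^{-1}\log q_{n+1}=\infty$, and
  \eqref{eq:growth} holds for $k_n=q_n$ along the good indices.
\end{lem}

\begin{proof}
  Fix $i\ge2$ and consider the indices with $\ell(q_n)=i$ that are not
  good. Each contributes at most $i^{-2}$ to the Brjuno series. Since
  $q_{n+2}\ge2q_n$, only $O(\log i)$ of them have $q_n<i^2t_i$. At
  most one has $q_{n+1}\ge t_{i+1}$. The others together contribute at
  most $(t_i\log K)\cdot4/(i^2t_i)$. The total is $O(i^{-2}\log i)$,
  which is summable in $i$. This proves the first claim.

  The chain rule and induction on $r$ give
  \begin{equation}\label{eq:chain}
    \|f^q\|_r\le\Bigl(2q\max_{0\le j\le q}\|Df^j\|_0\Bigr)^{C_r},
  \end{equation}
  where $C_r$ depends only on $f$ and $r$. Let $\ell(q)=i\ge2$ and
  $j\le q$. If $j\ge t_{i-1}$, Proposition \ref{prop:gap} applied to a
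  sequence beginning with $t_0,\dots,t_{i-2},j$ gives
  $\log\|Df^j\|_0\le\lambda^{i-1}q$. Otherwise $j\le\log_Kq$, and
  $\log\|Df^j\|_0=O(\log q)$. Hence
  \[
    \log\|f^q\|_r=O(\lambda^{\ell(q)}q+\log q)=o\bigl(q/\ell(q)^2\bigr).
  \]
  Since $\|q_n\alpha\|\le1/q_{n+1}$, the second claim follows.
\end{proof}

Thus Theorem \ref{thm:main} follows from Theorem \ref{thm:criterion}.

To see that \eqref{eq:growth} is necessary, assume \eqref{eq:SAR} and
fix $r$. Put $L=2+\|h_n\|_{r+1}$ and $u=h_n^{-1}fh_n$. For every $p$
we have $\|u-S_\alpha\|_r=o(L^{-p})$ as $n\to\infty$. By Dirichlet's
theorem there is $1\le k\le L^p$ with $\|k\alpha\|\le L^{-p}$. The map
$u^kS_{-k\alpha}$ is a composition of $k$ conjugates of $uS_{-\alpha}$
by rotations, so its $C^r$ norm is bounded for large $n$. Hence
$\|f^k\|_r\le L^{C}$, where $C$ depends only on $r$. Taking
$p=r(C+1)$ we obtain $k=k_r$ with $\|k\alpha\|\le2^{-r}$ and
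$\|f^k\|_r\le\|k\alpha\|^{-1/r}$. The sequence $(k_r)$ satisfies
\eqref{eq:growth}.

\subsection{Free Discs and Returns}

On $M^*$ we use coordinates $(\theta,J)\in\T\times(0,1)$ in which
$\mu=d\theta\,dJ$ and $S_t(\theta,J)=(\theta+t,J)$. The function $J$
is smooth on $M$. Let $\tau(\theta,J)=(\theta+1,J)$ on the universal
cover $\R\times(0,1)$. A \emph{lifted disc} is a bounded open
topological disc $D$ in this cover with $\tau^lD\cap D=\varnothing$
for all $l\ne0$. Every lift $F$ of an iterate $f^k$, $k\ge1$, has a
translation number $\rho(F)\in k\alpha+\Z$, common to all its orbits.

Part (1) of the next lemma is \cite[Lemma 3.1]{AFLXZ}, stated in the
universal cover.

\begin{lem}\label{lem:free}
  Let $F$ be a lift of a positive iterate of a pseudo-rotation, and
  let $D$ be a lifted disc.
  \begin{enumerate}
  \item If $FD\cap D=\varnothing$, then $\mu(D)\le|\rho(F)|$.
  \item For every integer $P\ge1$ there are integers $j$ and $l$ with
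    \[
      P\le j\le 2P^2/\mu(D),\qquad |j\rho(F)-l|\le1,\qquad
      F^jD\cap\tau^lD\ne\varnothing .
    \]
  \end{enumerate}
\end{lem}

\begin{proof}
  Franks' lemma \cite[Proposition 1.3]{F1} says that an orientation
  preserving homeomorphism of the plane without fixed points has no
  periodic disc chain. Such a chain is a cyclic sequence of open
  discs, pairwise equal or disjoint, each disjoint from its image and
  each having a positive iterate that meets the next.

  Suppose that $FD\cap D=\varnothing$. Consider the integers $l$ such
  that $F^jD\cap\tau^lD\ne\varnothing$ for some $j\ge1$. If one of
  them were zero, or two had opposite signs, translates of $D$ would
  form a periodic disc chain. So each return to the projection of $D$
  advances an orbit by at least one turn, always in the same
  direction. The frequency of visits of any orbit is thus at most
  $|\rho(F)|$, and Birkhoff's theorem gives (1).

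  For (2), choose $1\le j_0\le2P/\mu(D)$ and $l_0$ with
  $|j_0\rho(F)-l_0|\le\mu(D)/(2P)$. Put $j=Pj_0$ and $l=Pl_0$, and
  apply (1) to $\tau^{-l}F^j$.
\end{proof}

\subsection{Analytic Properties}

\subsubsection{Notation}

From now on we assume \eqref{eq:growth} and write
\[
  g=f^{k_n},\qquad \eps=\|k_n\alpha\|.
\]
The objects constructed below depend on $n$, and statements about them
are made for all large $n$. The constants $c,C>0$ and all implied
constants are independent of $n$.

We write $v=O_\infty(\delta)$ if $\|v\|_r=O(\delta)$ for every $r$. A
number is \emph{tame} if it is $O(\eps^{-p})$ for some $p$, and
\emph{negligible} if it is $O(\eps^{p})$ for every $p$. A function,
map or vector field is tame, or negligible, if each of its $C^r$ norms
is. Products and compositions of tame objects are tame. The inverse of
a tame diffeomorphism is tame if the Jacobian is bounded below by a
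power of $\eps$. The interpolation inequality on $M$,
\begin{equation}\label{eq:interp}
  \|v\|_r\le C\|v\|_0^{1-r/s}\|v\|_s^{r/s}\qquad(r\le s),
\end{equation}
shows that a tame $v$ is negligible as soon as $\|v\|_0$ is.

\subsubsection{Estimates}

The first estimate follows \cite{AFLXZ}.

\begin{lem}\label{lem:close}
  We have $g-\mathrm{id}=O_\infty(\eps^{1/3})$.
\end{lem}

\begin{proof}
  If $g$ moves $x$ by a distance $\delta$, then a ball of radius
  $c\delta/\|g\|_1$ about $x$ is disjoint from its image. This ball
  contains a disc of comparable radius in $M^*$. Some lift of $g$ has
  translation number $\pm\eps$, so Lemma \ref{lem:free}(1) gives
  $\delta\le C\|g\|_1\eps^{1/2}$. Now use \eqref{eq:growth} and
  \eqref{eq:interp} with $s=4r$.
\end{proof}

Interpolation of maps near the identity by flows is classical; see
\cite{BG} for the analytic case. We need a version that respects the
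ends of $M$ and the symmetry $f$.

\begin{lem}\label{lem:flow}
  There is a Hamiltonian vector field $X=O_\infty(\eps^{1/4})$,
  tangent to $\partial M$ and vanishing at the poles, with flow
  $\phi^t$ and Hamiltonian $H$, such that $g-\phi^1$ and $H\circ f-H$
  are negligible.
\end{lem}

\begin{proof}
  Let $\mathcal V$ be the space of smooth vector fields tangent to
  $\partial M$ and vanishing at the poles. On functions of mean zero,
  the divergence has a continuous linear right inverse $E$ with values
  in $\mathcal V$. Indeed, take the gradient of the solution of the
  Poisson equation, with Neumann conditions if there is a boundary,
  and cancel its values at the poles by a combination of fixed
  divergence free fields supported near them.

  Suppose that $e\in\diff^\infty(M,\mu)$ preserves the ends and
  $e-\mathrm{id}=O_\infty(\delta)$, where $\delta\le\eps^{1/3}$. Using
  an auxiliary metric that is a product near $\partial M$, write
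  $e(x)=\exp_xZ'(x)$ with $Z'\in\mathcal V$ and $Z'=O_\infty(\delta)$.
  Since $e$ preserves area, $\dv Z'=O_\infty(\delta^2)$. The
  divergence free field $Z=Z'-E\dv Z'$ therefore satisfies
  $\phi^1_Z-e=O_\infty(\delta^2)$.

  Starting with $X_0=0$, we construct divergence free fields
  $X_i\in\mathcal V$ with
  \[
    X_i=O_\infty(\eps^{1/3}),\qquad
    g-\phi^1_{X_i}=O_\infty(\eps^{(i+1)/3}).
  \]
  Given $X_i$, apply the last paragraph to $e=\phi_{X_i}^{-1}g$ with
  $\delta=\eps^{(i+1)/3}$, and put $X_{i+1}=X_i+Z$. The isotopy
  $\phi_{X_i}^{-t}\phi^t_{X_{i+1}}$ is generated by
  $(\phi^t_{X_i})^*Z=Z+O_\infty(\eps^{1/3}\delta)$, which gives the
  estimate for $i+1$. Let $X=X_{i(n)}$, where $i(n)\to\infty$
  sufficiently slowly. Then $X=O_\infty(\eps^{1/4})$ and $g-\phi^1$ is
  negligible. Since $X$ is divergence free and tangent to
  $\partial M$, it has a Hamiltonian $H$, constant on each end.

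  As $f$ commutes with $g$, the time-one maps of $X$ and $f^*X$ differ
  negligibly. Put $Y=X-f^*X$. Up to time one, the orbits of a point
  $x$ under the two fields stay within $C\|Y\|_0$ of each other and
  within $C\eps^{1/4}$ of $x$. Their endpoints thus differ by
  $Y(x)+O(\eps^{1/4}\|Y\|_1)$. By \eqref{eq:interp}, for every $s$,
  \[
    \|Y\|_0\le\text{negligible}+C_s\eps^{1/4}\|Y\|_0^{1-1/s}.
  \]
  Hence $\|Y\|_0=O(\eps^{s/4})$ for every $s$, and $Y$ is negligible.
  Its Hamiltonian $H-H\circ f$ vanishes on the ends, so it is
  negligible too.
\end{proof}

We use the standard metric of area one, so that $|\nabla H|=|X|$. For
large $n$, the function $|X|$ is at most $1$ and is $1$-Lipschitz. In
the charts of a fixed finite atlas, Gronwall's inequality gives the
pointwise estimate
\begin{equation}\label{eq:disp}
  g(z)-z=X(z)+O\bigl(\eps^{1/4}|X(z)|\bigr)+\text{negligible}.
\end{equation}

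\subsection{Construction of the Conjugating Maps}

\begin{lem}\label{lem:h}
  There is a tame $h\in\diff^\infty(M,\mu)$, preserving the
  orientation and each end, that carries the orbits of $S$ to the
  orbits of $X$. Moreover $J\circ h^{-1}=\psi\circ H$ for a function
  $\psi$ with tame Lipschitz constant.
\end{lem}

We describe the flow first near the ends and then in between.

\subsubsection{The Ends}

At a pole take the smooth area preserving chart
$z=\sqrt{J/\pi}\,e^{2\pi i\theta}$, with $1-J$ in place of $J$ if the
pole is at $J=1$. Let $A=DX(0)$, a small matrix of trace zero. The
matrix $Dg(0)$ acts on directions with rotation number $k_n\alpha$, so
its trace is $2\cos2\pi\eps$. It differs negligibly from $e^A$, whose
trace is $2\cos\sqrt{\det A}$. Therefore
\[
  \det D^2H(0)=\det A=(2\pi\eps)^2+\text{negligible}.
\]
Write $H(z)-H(0)=\pm\langle B(z)z,z\rangle$, where
$B(z)=\pm\int_0^1(1-t)D^2H(tz)\,dt$. Since
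$B=O_\infty(\eps^{1/4})$, for the right choice of sign the eigenvalues
of $B(z)$ lie in $[\eps^2,1]$ when $|z|\le\eps^3$. On this disc put
$\kappa(z)=B(z)^{1/2}z$. This map is tame and
\[
  H=H(0)\pm|\kappa|^2 .
\]
The singular values of $D\kappa(0)$ lie in $[\eps,1]$, and
$D\kappa(z)-D\kappa(0)=O(\eps^{-1}|z|)=O(\eps^2)$. So $\kappa$ is an
orientation preserving embedding with tame inverse, and its image
contains the disc of radius $\eps^4/2$. We call $\{|\kappa|<\eps^5\}$
the \emph{cap} at this pole. On its boundary $|X|\ge c\eps^6$.

On a boundary circle of $M$, the map $g$ has a lift
$\theta\mapsto\theta+d(\theta)$ with $d=O_\infty(\eps^{1/3})$. The
function $d$ has no zero; say $d>0$, with minimum $d_0$ at $\theta_0$.
Then $d\le2d_0$ on $[\theta_0,\theta_0+d_0^{1/2}]$, so the first
$i=\lfloor d_0^{-1/2}/2\rfloor$ iterates of $\theta_0$ stay in this
interval. The translation number is thus at most $1/i$. It is also at
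least $\eps$, so $d_0\ge c\eps^2$. By \eqref{eq:disp},
$|X|\ge c\eps^2$ on $\partial M$.

Let $N$ be $M$ with the caps removed. It is a closed annulus,
invariant under the flow, and we have shown that
\begin{equation}\label{eq:bdry}
  |X|\ge\eps^7\quad\text{on }\partial N .
\end{equation}

\subsubsection{Slow Points}

Put $m=\eps^{20}$. A closed curve in $N$ is \emph{essential} if it is
not contractible in $N$.

\begin{lem}\label{lem:slow}
  An essential closed orbit of $X$ that contains a point $x$ with
  $|X(x)|\le2m$ has period at least $\eps^{-4}$.
\end{lem}

\begin{proof}
  Take an area preserving chart from a fixed finite atlas, translated
  so that $x=0$. By \eqref{eq:bdry}, the distance from $x$ to
  $\partial N$ is at least $\eps^7/2$. So the disc
  $\Delta=\{|z|\le m^{1/2}\}$ lies in the interior of $N$. On $\Delta$
  we have
  \[
    X(z)=Az+O(m),\qquad\text{where } A=DX(0),\quad \tr A=0,\quad\|A\|\le1 .
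  \]

  Suppose that $|\det A|>m^{2/5}$. Then $|Az|\ge m^{9/10}$ on
  $\partial\Delta$, and \eqref{eq:disp} gives $g(z)-z=Az+o(|Az|)$
  there. Hence $g-\mathrm{id}$ has non-zero degree on
  $\partial\Delta$, and $g$ has a fixed point in $\Delta\subset M^*$.
  This is impossible.

  So $|\det A|\le m^{2/5}$. As $A^2=-(\det A)I$, we get
  $\|e^{tA}\|\le C(1+t)$ for $0\le t\le m^{-1/5}$. For such $t$, and
  as long as the orbit $z(t)$ of $x$ stays in $\Delta$, variation of
  constants gives
  \[
    |z(t)|\le C(1+t)^2m\le Cm^{3/5}<m^{1/2}.
  \]
  The orbit therefore stays in $\Delta$ up to time
  $m^{-1/5}=\eps^{-4}$. Being essential, it cannot close up before
  then.
\end{proof}

\subsubsection{Bands}

Let $V=\nabla H/|\nabla H|^2$. A \emph{band} is an annulus
$W=\bigcup_{s\in I}C_s\subset N$ on which $|X|\ge m$, where $I$ is a
closed interval of length at least $m^2$, each $C_s$ is an essential
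closed orbit on which $H=s$, and the flow of $V$ carries these orbits
to one another. Let $T(s)$ be the period of $C_s$, and let $\sigma$ be
an integral curve of $V$ with $\sigma(s)\in C_s$. Define coordinates
on $W$ by
\[
  \Psi:\T\times I\to W,\qquad
  \Psi(\vartheta,s)=\phi^{\vartheta T(s)}(\sigma(s)).
\]
In these coordinates $\mu=T(s)\,d\vartheta\,ds$ and
$\phi^t(\vartheta,s)=(\vartheta+t/T(s),s)$.

\begin{lem}\label{lem:band}
  For any band, $T$, $1/T$, $\Psi$ and $\Psi^{-1}$ are tame.
\end{lem}

\begin{proof}
  Let $dt$ denote time along the orbits. The divergence theorem gives
  \[
    \frac{d}{ds}\oint_{C_s}v\,dt=\oint_{C_s}\dv(vV)\,dt
  \]
  for any smooth function $v$. With $v=1$ we get
  $|T'|\le Cm^{-2}T$, so $T$ varies by a bounded factor on intervals
  of length $m^2$. Since $\int_IT\,ds\le1$, we have $T\le Cm^{-2}$.
  The field $V$ is tame on $W$, so iterating the formula shows that
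  $T$ is tame. An essential curve has length at least $c\eps^5$, so
  $T\ge c\eps^5$ and $1/T$ is tame. The curve $\sigma$ is tame because
  $\sigma'=V(\sigma)$.

  For a unit vector $\xi$ at a point of $W$, write
  $D\phi^t\xi=a(t)X+b(t)\nu$, where $\nu$ is the unit normal to the
  orbit. The flow preserves $X$ and the area, so $b(t)|X|$ is constant
  and $|b(t)|\le1/m$. The tangential part of the variational equation
  gives $|a'(t)|\,|X|\le C|b(t)|$. Hence
  \[
    \|D\phi^t\|\le C(1+|t|)m^{-2}\quad\text{on }W .
  \]
  Each higher derivative of $\phi^t$ satisfies the same linear
  equation, with an inhomogeneous term that is polynomial in the lower
  derivatives. By variation of constants and induction,
  $(t,x)\mapsto\phi^t(x)$ is tame for $x\in W$ and $|t|\le Cm^{-2}$.
  So $\Psi$ is tame. Its Jacobian is $T$, so $\Psi^{-1}$ is tame.
\end{proof}

\begin{prop}\label{prop:band}
  The whole annulus $N$ is a band.
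\end{prop}

\begin{proof}
  Push one component of $\partial N$ into $N$ by the flow of $\pm V$.
  Continue until the first time at which the moving circle either
  meets $\partial N$ again or contains a point where $|X|=m$. Such a
  time exists because $H$ is bounded and the speed is at most $1/m$.
  The function $H$ is constant on each moving circle, so each is an
  essential closed orbit. If the last one meets $\partial N$, it is
  the other component of $\partial N$. The circles then fill $N$,
  which takes a time at least $cm$, and we are done.

  Suppose instead that the last circle contains a point $x$ with
  $|X(x)|=m$. By \eqref{eq:bdry}, the elapsed time is at least
  $m\eps^7/2\ge m^2$. The circles swept out during the last $m^2$
  units of time form a band $W$. Each of them passes within $m$ of
  $x$, so Lemma \ref{lem:slow} gives $T\ge\eps^{-4}$ throughout $W$.

  By Lemmas \ref{lem:flow} and \ref{lem:band}, and since $W$ is
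  essential, $g$ has a lift $G$ such that
  \[
    G(\vartheta,s)=\bigl(\vartheta+1/T(s),\,s\bigr)+\text{negligible}
  \]
  for $\vartheta\in\R$ and $s$ in the middle half of $I$. In these
  coordinates $\tau$ shifts $\vartheta$ by $\pm1$. Let $D$ be the
  lifted disc on which $0<\vartheta<1$ and $s$ lies in the open middle
  third of $I$. Then $\mu(D)\ge m^2$. Lemma \ref{lem:free}(2), with
  $P=\lceil\eps^{-4}\rceil$, gives a tame $j\ge\eps^{-4}$ and an
  integer $l$ such that $G^jD$ meets $\tau^lD$ and
  \[
    |l|\ge j|\rho(G)|-1\ge j\eps-1 .
  \]
  On the other hand, since $j$ is tame, an orbit starting in $D$ keeps
  $s$ in the middle half of $I$ for $j$ steps. Each step changes
  $\vartheta$ by at most $2\eps^4$, so $|l|\le2j\eps^4+1$. These two
  bounds are incompatible.
\end{proof}

\subsubsection{Proof of Lemma \ref{lem:h}}

We now know that the poles are the only critical points of $H$ and
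that its other level sets are circles separating the ends. Let
$\mathcal J(x)$ be the area between the end $\{J=0\}$ and the level
set of $x$. Then $\mathcal J=\psi\circ H$, and $|\psi'|=T$ on $H(N)$.
By Lemma \ref{lem:band} the map
\begin{equation}\label{eq:aa}
  N\to M,\qquad(\theta,J)=(\pm\vartheta,\mathcal J),
\end{equation}
is a tame area preserving embedding. We choose the sign so that it
preserves the orientation.

Near a pole we use an explicit form of the isochore Morse lemma
\cite{CV}. On $\{|\kappa|\le2\eps^5\}$, let $w$ be the density of
$\mu$ in the complex coordinate $\kappa$. Both $w$ and $1/w$ are tame.
Put
\[
  \bar w(\kappa)=\int_0^1w(e^{2\pi it}\kappa)\,dt,\quad
  a(\kappa)=\int_0^1t\,\frac{w(e^{2\pi it}\kappa)}{\bar w(\kappa)}\,dt,\quad
  b(\kappa)=\int_0^12t\,\bar w(t\kappa)\,dt,
\]
and define the smooth tame map
\[
  \zeta(\kappa)=\sqrt{b(\kappa)}\,e^{2\pi ia(\kappa)}\kappa .
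\]
It sends each circle about the origin to a circle about the origin,
whose Euclidean area $\pi b|\kappa|^2$ equals the $\mu$-area enclosed
by the first. Integration by parts gives
$\frac{d}{ds}\big|_{s=0}a(e^{2\pi is}\kappa)=w/\bar w-1$, so the
angular derivative of $\zeta$ is $w/\bar w$. Hence $\zeta$ is an
orientation preserving embedding that takes $\mu$ to Euclidean area.
Regard it as a map into $M$ through the chart $z$. Then
$J\circ\zeta=\mathcal J$. In the cap $|\psi'|=\pi\bar w$, so the
Lipschitz constant of $\psi$ is tame.

On the overlap $\{\eps^5\le|\kappa|\le2\eps^5\}$, the maps $\zeta$ and
\eqref{eq:aa} preserve area and orientation and have the same
$J$-component. Their $\theta$-components therefore differ by a
function $\gamma(\mathcal J)$, which is tame. The overlap has area at
least $c\eps^{10}$, so there is a tame cutoff $\chi(\mathcal J)$ equal
to $1$ near its inner circle and to $0$ near its outer circle. After
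adding $\chi\gamma$ to the $\theta$-component of \eqref{eq:aa}, we can
glue this map to $\zeta$. Doing so at each pole gives a tame area
preserving diffeomorphism of $M$, and we let $h$ be its inverse. \qed

\subsection{Completing the Construction}

\begin{prop}\label{prop:final}
  The map $u=h^{-1}fh$ differs negligibly from $S_\alpha$.
\end{prop}

\begin{proof}
  The map $u$ is a tame pseudo-rotation with rotation number $\alpha$.
  The function $\eta=J\circ u-J$ is tame, and $\|\eta\|_0$ is
  negligible by Lemmas \ref{lem:flow} and \ref{lem:h}. So $\eta$ is
  negligible. Write the lift of $u$ with translation number $\alpha$
  as
  \[
    U(\theta,J)=\bigl(\theta+\omega(\theta,J),\,J+\eta(\theta,J)\bigr).
  \]
  Fix $p$. On the region $\eps^p\le J\le1-\eps^p$ we have
  $|D\omega|\le\eps^{-p_1}$ for some $p_1=p_1(p)$. Preservation of
  area reads
  \[
    (1+\partial_\theta\omega)(1+\partial_J\eta)
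    -\partial_J\omega\,\partial_\theta\eta=1,
  \]
  so $\partial_\theta\omega$ is negligible on this region.

  Let $2\eps^p\le J_0\le1-2\eps^p$, put $\omega_0=\omega(0,J_0)$, and
  fix any $p_2>p$. When $|J-J_0|\le2\eps^{p_2}$ we have
  $|\omega-\omega_0|\le3\eps^{p_2-p_1}$. Apply Lemma \ref{lem:free}(2)
  to $U$ with
  \[
    D=(0,1)\times(J_0-\eps^{p_2},J_0+\eps^{p_2}),\qquad
    P=\lceil\eps^{-p_2}\rceil .
  \]
  We obtain a tame $j\ge\eps^{-p_2}$, an integer $l$ with
  $|j\alpha-l|\le1$, and an orbit going from $D$ to $\tau^lD$ in $j$
  steps. As $\eta$ is negligible, this orbit stays in
  $|J-J_0|\le2\eps^{p_2}$. Hence
  $|j\omega_0-l|\le1+3j\eps^{p_2-p_1}$, and
  \[
    |\omega_0-\alpha|\le2\eps^{p_2}+3\eps^{p_2-p_1},
  \]
  uniformly in $J_0$. Since $p_2$ is arbitrary, the distance between
  $u$ and $S_\alpha$ is negligible on $\{2\eps^p\le J\le1-2\eps^p\}$.

  This set is $C\eps^{p/2}$-dense in $M$, so
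  $\|u-S_\alpha\|_0=O(\eps^{p/2}\|u\|_1)$. Since $p$ is arbitrary and
  $u$ is tame, $\|u-S_\alpha\|_0$ is negligible. By \eqref{eq:interp},
  so is $u-S_\alpha$.
\end{proof}

As $h$ and $h^{-1}$ are tame, $f-hS_\alpha h^{-1}$ is negligible and
\eqref{eq:SAR} holds. This proves Theorem \ref{thm:criterion}, and
with it Theorem \ref{thm:main}.

\section{Eigenvalues}

We use the following fact, which is proved by approximating with
continuous functions. If $F_n$ and $G_n$ preserve $\mu$ and the
distance between $F_n(x)$ and $G_n(x)$ tends to zero in measure, then
$\varphi\circ F_n-\varphi\circ G_n\to0$ in $L^2$ for every
$\varphi\in L^2(M,\mu)$.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
  Carry out the construction with $k_n=q_n$, where $n$ runs over the
  good indices of Lemma \ref{lem:good}. Then
  $q_n<q_{n+1}\le1/\eps$. Let $\varphi\ne0$ satisfy
  $\varphi\circ f=e^{2\pi i\beta}\varphi$.

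  By Lemma \ref{lem:close}, $\|g^j-\mathrm{id}\|_0\to0$ uniformly in
  $0\le j\le\eps^{-1/4}$. Hence, for large $n$, we have
  $\|jq_n\beta\|<1/4$ for all these $j$. It follows that
  \begin{equation}\label{eq:beta}
    \|q_n\beta\|\le\eps^{1/4}\le q_{n+1}^{-1/4}.
  \end{equation}

  Suppose first that $\beta$ is irrational, with denominators $r_k$.
  If $r_k\le q_n<r_{k+1}$, then
  $\|q_n\beta\|\ge\|r_k\beta\|\ge1/(2r_{k+1})$. So \eqref{eq:beta}
  gives $\log q_{n+1}\le4\log(2r_{k+1})$. For large $k$, summing over
  the good $n$ with $r_k\le q_n<r_{k+1}$ yields
  \[
    \sum_n\frac{\log q_{n+1}}{q_n}\le16\,\frac{\log(2r_{k+1})}{r_k}.
  \]
  By Lemma \ref{lem:good}, the sum of the left-hand sides over $k$
  diverges. Thus $\beta$ is non-Brjuno.

  Suppose now that $\beta$ is rational. By \eqref{eq:beta},
  $q_n\beta\in\Z$ for large good $n$, so $\varphi\circ g=\varphi$. We
  show that powers of $g$ approximate $f$. By Proposition
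  \ref{prop:final}, $\|f^i-hS_{i\alpha}h^{-1}\|_0$ is negligible for
  tame $i$. Taking $i=q_n$, we see that the map
  \[
    h^{-1}\phi^1h:(\theta,J)\mapsto(\theta\pm1/T,\,J)
  \]
  is negligibly close to $S_{q_n\alpha}$. Here $T$ is the period of
  the corresponding orbit of $X$. Consequently $T\le2/\eps$ when
  $\eps\le J\le1-\eps$.

  Choose $0\le j\le1/\eps$ and $|t|\le\eps$ with
  $\alpha=jq_n\alpha+t \bmod1$. Then $f$ is negligibly close to
  $hS_th^{-1}\circ g^j$. Outside a set of measure $2\eps$, the map
  $hS_th^{-1}$ moves points along the flow for a time $|t|T\le2$, and
  so by a distance $O(\eps^{1/4})$. Therefore
  $\varphi\circ f=\lim\varphi\circ g^j=\varphi$, and
  $e^{2\pi i\beta}=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:analytic}]
  We use two known results, in the form recalled in
  \cite[Section 2]{AFLXZ}. By the structure theorem of Franks and
  Handel \cite{FH}, a transitive smooth area and orientation
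  preserving diffeomorphism of the disc or the sphere with zero
  topological entropy is a pseudo-rotation, once its fixed points are
  moved to the poles by an area preserving change of coordinates. By
  R\"ussmann's theorem \cite{R}, an elliptic fixed point of an analytic
  area preserving map with Brjuno rotation number is surrounded by
  invariant simple closed curves.

  Such curves are incompatible with transitivity. So if $f$ is
  transitive, its rotation number is non-Brjuno, and Theorem
  \ref{thm:main} gives (1). If $f$ were isomorphic to an odometer or
  to $R_\beta$ with $\beta$ Brjuno, it would be ergodic and hence
  transitive. It would also have an eigenvalue excluded by Theorem
  \ref{thm:eigen}. This proves (2).
\end{proof}

\end{document}
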